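# Breathers for nonlinear Schrödinger equations with smooth nonlinearity in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** In every space dimension we construct smooth nonlinearities for which the translation invariant nonlinear Schrödinger equation has an exact *breather*: an exponentially localized solution whose modulus is periodic and non-constant in time. The nonlinearity can be chosen compactly supported away from the origin, so soliton resolution fails within the mass-supercritical, energy-subcritical class. It can also be chosen arbitrarily $C^\infty$-close to the cubic one in dimension two, or to the quintic one in dimension one. The nonlinearity is an unknown of a Nash–Moser scheme and is used to cancel the radiation of all harmonics. A saddle point of the density makes the loss of derivatives multiplicative, and the main estimate keeps its factor below the critical value $2$.

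## 1. Introduction

On $\mathbb R^d$, $d\ge1$, we consider the equation
$$i\partial_tu+\Delta u+g(|u|^2)u=0,\qquad g\in C^\infty([0,\infty);\mathbb R),\quad g(0)=0. \tag{1.1}$$
The soliton resolution conjecture [18, 21] predicts that solutions bounded in $H^1$ split asymptotically into solitons and a free wave. A localized solution whose modulus oscillates periodically, which we call a breather, does not split in this way. The one-dimensional cubic equation has breathers [16], and this is usually attributed to its integrability.

For $d\ge5$ and general mass-supercritical, energy-subcritical nonlinearities, Tao [21] proved that bounded radial solutions approach a compact attractor, up to a free wave. Soliton resolution then requires a rigidity statement, namely that the attractor contains only solitons. We show that this rigidity fails in that class.

**Informal Theorem.** *For every $d\ge1$ there is $g\in C_c^\infty((0,\infty))$ such that (1.1) has a smooth, radial, exponentially localized breather. For $d=1,2$, breathers also exist for suitable arbitrarily $C^\infty$-small perturbations of $g(\rho)=\rho^{2/d}$.*

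The precise statements are Theorem 1.1 and Corollary 1.2.

To our knowledge, breathers for equations of the form (1.1) were known only in the integrable case and for the singular nonlinearity $g=\log$, see Białynicki-Birula & Mycielski [2] and Ferriere [10]. Alejo & Corcho [1] give nonexistence results based on virial identities. The reason to expect rigidity was identified by Sigal [17]: the high harmonics of a periodic motion lie in the continuous spectrum and carry energy away. Under a Fermi golden rule, this damps the internal oscillations of solitary waves, see Buslaev & Perelman [3], Soffer & Weinstein [19] and Cuccagna [7]. Slowly damped oscillations appear in the modulation theory of perturbed critical equations, see Fibich & Papanicolaou [11].

The parallel question for real wave equations is classical. A. Weinstein [22] constructed periodic solutions decaying on a half-line by using space as the evolution variable. Denzler [9] and Mandel [15] proved rigidity properties of the sine-Gordon breather. Cyncynates & Giurgica-Tiron [8] discuss the suppression of finitely many radiating harmonics by a tuning of the potential.

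Our starting point is the work of Franzoi, Masmoudi & Montalto [12] on space quasi-periodic steady Euler flows. They regard the nonlinearity of a semilinear equation as an unknown. They first design an equilibrium whose linearization has the desired spectrum, and read the nonlinearity off the equilibrium. They then modify it near critical values of the equilibrium, on a scale tied to the amplitude, and conclude by spatial dynamics and a Nash–Moser scheme with a counterterm. We follow this plan. In [12] finitely many modes oscillate in space. Here infinitely many do, all of them must be switched off, and the nonlinearity itself becomes the counterterm.

### 1.1 Main result

All functions of $x$ are radial. We write $z:=|x|^2$ and $\nu:=d/2$. Let $\phi$ be a positive solution, vanishing at infinity, of $-\Delta\phi+\phi=g(\phi^2)\phi$. It decays with all its derivatives at any exponential rate less than $1$. Set
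$$L_-:=-\Delta+1-g(\phi^2),\qquad L_+:=L_--2g'(\phi^2)\phi^2 .$$
We call $\phi$ a *critical ground state* if

- **(H1)** $\partial_z\phi<0$ for all $z\ge0$;
- **(H2)** $L_+$ has no radial kernel in $L^2$;
- **(H3)** $\xi:=L_+^{-1}\phi$ satisfies $\langle\xi,\phi\rangle=0$ and $\xi(0)\ne0$.

**Theorem 1.1 (Breathers near a critical ground state).** *Let $d\ge1$ and let $g$ have a critical ground state $\phi$. Let $K\in\mathbb N$ and $\varepsilon_0>0$, and let $I\subset(0,\infty)$ be a bounded open interval containing $\phi(0)^2$. Then there exist a nonlinearity $\tilde g$, a frequency $\omega\in(0,\varepsilon_0)$ and $v\in C^\infty(\mathbb T\times\mathbb R^d)$ such that:*

1. *$\tilde g-g\in C_c^\infty(I)$ and $\|\tilde g-g\|_{C^K}<\varepsilon_0$;*
2. *$u(t,x):=e^{it}v(\omega t,x)$ solves (1.1) with nonlinearity $\tilde g$;*
3. *$\|v-\phi\|_{L^\infty}<\varepsilon_0$, and $v$ and all its derivatives are $O(e^{-|x|/2})$;*
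4. *$\tau\mapsto|v(\tau,0)|$ is even and strictly decreasing on $[0,\pi]$.*

**Corollary 1.2 (Failure of soliton resolution).** *Theorem 1.1 applies to $g(\rho)=\rho^{2/d}$ for $d=1,2$, and to some $g\in C_c^\infty((0,\infty))$ for every $d\ge1$. The resulting solution has compact orbit in $H^1$. It admits no decomposition*
$$u(t)=\sum_{j=1}^Je^{i\Theta_j(t,x)}Q_j(x-x_j(t))+e^{it\Delta}u_++o_{L^2}(1),\qquad t\to+\infty, \tag{1.2}$$
*with $J\ge0$, $Q_j\in L^2\setminus\{0\}$, $u_+\in L^2$, real $\Theta_j$, and $|x_j-x_k|\to\infty$ for $j\ne k$.*

We add three comments.

1) *The hypotheses.* The first condition in (H3) says that the mass is stationary along the branch of standing waves through $\phi$. The second says that the central amplitude is not.

2) *The class of equations.* If $\tilde g\in C_c^\infty((0,\infty))$, all $H^1$ solutions are global and bounded. The function $\tilde g(|u|^2)u$ obeys power-type upper bounds with every exponent, so it is covered by [21] when $d\ge5$.

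3) *What is not claimed.* The nonlinearity $\tilde g$ satisfies infinitely many constraints and is not analytic. We say nothing about soliton resolution for pure powers, for generic nonlinearities or for generic data.

### 1.2 Strategy of the proof

We must solve
$$Pv-g(|v|^2)v=0,\qquad P:=-i\omega\partial_\tau-\Delta+1 . \tag{1.3}$$
There are three main difficulties.

- Each harmonic $e^{-in\tau}$ with $n\omega>1$ imposes a solvability condition.
- The resonant wave numbers $\sqrt{n\omega-1}$ are not uniformly separated. All large ones interact with the nonlinearity at the single point $x=0$.
- The density $|v|^2$ has a saddle point at $(\tau,x)=(\pi,0)$, where the natural estimates lose half of the derivatives.

**A ground state with a slow mode.** As in [12], we deform the profile $\phi$ and recover the nonlinearity from it. This produces an internal mode whose first $N$ harmonics do not radiate. We obtain an approximate breather of amplitude $\epsilon$ with error $O(\epsilon^{N+1})$.

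**The nonlinearity as a point source.** We change $g$ near the interval, of length about $2\epsilon$, swept by $|v(\tau,0)|^2$. Modulo the range of the linearized operator, this acts as a source $\psi(\tau)\delta(x)$, where $\psi$ is essentially an arbitrary even function. It supplies one parameter for each harmonic.

**The loss of derivatives.** The nonlinearity is recovered by writing $\psi$ as a function of $\cos\tau$. Near $\tau=\pi$, a frequency $\theta$ in $\tau$ becomes a frequency $\theta^2$ in $\cos\tau$, and the level set through the saddle carries this frequency to other times. A loss $\theta\mapsto\theta^2$ is exactly where Newton schemes can fail, see Łojasiewicz & Zehnder [14].

We therefore measure all regularity in $\cos\tau$. A wave of temporal frequency $n$ crosses the soliton in a time of order $n^{-1/2}$, so the linear problem is almost local in time. A commutator estimate based on this fact gives the loss $\theta\mapsto\theta^{4/3}$. We use it twice and end with the exponent $17/9<2$.

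**The parameters.** They are chosen in this order:

- the integers $\sigma$ and $C_0$, which depend only on $d$;
- the order $N$, which depends on $d$ and $K$;
- the deformation parameter $\varsigma$, which fixes the frequency $\lambda$ and the weight $\kappa$;
- the amplitude $\epsilon$.

Constants in $\lesssim$ may depend on the first three items and on the number of derivatives. They never depend on $\epsilon$ or on the frequency scales $\theta,\vartheta,\Lambda,L$.

**Outline of the paper.** Section 2 introduces the spaces, and Section 3 constructs the approximate breather. Section 4 defines the nonlinear functional and the radiation operator. Section 5 contains the reduction to a point source. We solve the linearized equation in Section 6 and prove the main results in Section 7.

## 2. Functional setting

We have $\Delta=4(z\partial_z^2+\nu\partial_z)$. Hence smooth radial functions satisfy
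$$\partial_zw(z)=\tfrac14\int_0^1t^{\nu-1}(\Delta w)(tz)\,dt. \tag{2.1}$$
For $w=\sum w_ne^{-in\tau}$, we denote by $w_+$ the part with $n\ge1$ and by $w_-$ the rest. We call $w$ *reversible* if $w(-\tau)=\overline{w(\tau)}$. A smooth reversible function has the form
$$w=w^e(c,z)+i\sin\tau\,w^o(c,z),\qquad c:=\cos\tau,$$
with $w^e,w^o$ real and smooth. Derivatives in $c$ act on this pair.

Given $\kappa\in(\frac12,1)$, let
$$X^s:=L^1\big(e^{\kappa|x|}dx;H^s(\mathbb T)\big),\qquad Y:=X^0\oplus L^2(\mathbb T)\,\delta ,$$
where $\delta$ is the Dirac mass at $x=0$.

Put $\mathsf r:=\sqrt{1+z}$. For reversible $w$, let $\|w\|_k$ be the norm of $\mathsf r^{d-1}e^{\kappa\mathsf r}(w^e,w^o)$ in $W^{k,1}$ of the half-strip $\{|c|<1,\ \mathsf r>1\}$. For functions on $I$, $\|\cdot\|_k$ is the norm of $W^{k,1}(I)$. These norms satisfy the usual interpolation inequalities, and $\|\cdot\|_{k+2}$ controls $k$ derivatives uniformly. We set
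$$\|w\|_{k,\theta}:=\max_{j\le k}\theta^{-j}\|w\|_j .$$
Stein's extension operator [20] is bounded on all the spaces $W^{k,p}$ at once. Composing it with a convolution gives smoothing operators $\Pi_\theta$ such that
$$\|\Pi_\theta w\|_j\lesssim\theta^{(j-k)_+}\|w\|_k,\qquad \|w-\Pi_\theta w\|_j\lesssim\theta^{j-k}\|w\|_k\quad(j\le k\text{ in the second bound}). \tag{2.2}$$

**Weighted time derivatives.** For $\vartheta\ge1$ define
$$m_\vartheta(\tau):=(\sin^2\tau+\vartheta^{-2/3})^{1/2},\qquad Z_k:=(\vartheta m_\vartheta)^{-k}\partial_\tau^k .$$
The function $\vartheta m_\vartheta$ increases with $\vartheta$.

**Lemma 2.1.** *For $\vartheta\ge8$ and smooth reversible $f(\tau)$,*
$$\|Z_kf\|_{L^\infty}\lesssim\max_{j\le k}\vartheta^{-j}\|\partial_c^jf\|_{L^\infty},\qquad \|\partial_c^kf\|_{L^\infty}\lesssim\vartheta^{2+4k/3}\max_{j\le2k+2}\|Z_jf\|_{L^2}.$$

*Proof.* In $\partial_\tau^kf^e$, the coefficient of $\partial_c^jf^e$ is $O(|\sin\tau|^{(2j-k)_+})$. Since $\vartheta^j|\sin\tau|^{(2j-k)_+}\le(\vartheta|\sin\tau|+\vartheta^{1/2})^k$, the first bound follows.

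For the second, passing from $L^2$ to $L^\infty$ costs one more $Z$-derivative and a factor $\vartheta$. Where $|\sin\tau|\ge\vartheta^{-1/3}$, each $\partial_c=-(\sin\tau)^{-1}\partial_\tau$ costs $O(\vartheta)$. On the remaining interval around $\tau=0$, we use $F(\tau)/\tau=\int_0^1F'(t\tau)dt$ for odd $F$. This bounds $\partial_c^kf$ by at most $2k+1$ derivatives in $\tau$ on the same interval, and each costs $O(\vartheta^{2/3})$. The interval around $\pi$ is treated in the same way. ∎

**Integration from infinity.** We solve radial equations with $r=|x|$ as the evolution variable.

**Lemma 2.2.** *Let $0<\kappa_0<\kappa'$ and $E\ge-\kappa_0^2$. For $h\in L^1(e^{\kappa'|x|}dx)$ there are a unique $w=\mathcal V_Eh$ in the same space and a unique number $F$ with $(-\Delta-E)w=h+F\delta$. They are given by*
$$w(r')=-\int_{r'}^\infty K_E(r,r')h(r)\Big(\frac r{r'}\Big)^{d-1}dr,\qquad F=-\int h\,j_E\,dx,$$
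*with $|K_E(r,r')|\lesssim\langle E\rangle^{-1/2}e^{\kappa_0(r-r')}$ and $|j_E(r)|\le e^{\kappa_0r}$. The operator $\mathcal V_E$ is analytic in $E$.*

*Proof.* Let $j_E$ and $K_E(\cdot,r')$ solve $e''+\frac{d-1}re'+Ee=0$ with Cauchy data $(1,0)$ at $0$ and $(0,1)$ at $r'$, respectively. If $E>0$, then $e'^2+Ee^2$ is non-increasing, so $|j_E|\le1$ and $|K_E|\le\min(r-r',E^{-1/2})$. If $E\le0$, we compare with $\cosh$ and $\sinh$.

Green's identity gives the formula for $w$, and the kernel bound gives boundedness. The quantity $r^{d-1}w'=\int_r^\infty(h+Ew)r^{d-1}dr$ has a limit at $0$, so the singular part of $\Delta w$ is a multiple of $\delta$. Pairing with $j_E$ identifies it. No nonzero homogeneous solution on $r>0$ decays at the rate $\kappa'$, which gives uniqueness. Finally, $\mathcal V_{E+e}=(1-e\mathcal V_E)^{-1}\mathcal V_E$ for small $e$. ∎

## 3. A ground state with a slow internal mode

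We first give examples of critical ground states. We then deform one of them and construct the approximate breather.

### 3.1 Critical ground states

**Lemma 3.1.** *There is a critical ground state for $g(\rho)=\rho^{2/d}$ if $d=1,2$, and for some $g\in C_c^\infty((0,\infty))$ in every dimension.*

*Proof.* Let $p_0=1+4/d$. The equation $-\Delta\phi+\phi=\phi^{p_0}$ has a positive radial solution vanishing at infinity, with $\phi'(r)<0$ for $r>0$, and its linearization has no radial kernel [13, 23]. Moreover $\Delta\phi(0)\ne0$, since otherwise $\phi$ would be constant. So (H1) and (H2) hold. For a pure power $p$, scaling gives
$$\xi=-\tfrac1{p-1}\phi-\tfrac12x\cdot\nabla\phi,\qquad\langle\xi,\phi\rangle=\big(\tfrac d4-\tfrac1{p-1}\big)\|\phi\|_{L^2}^2. \tag{3.1}$$
This proves the first claim.

Let $g_{p,\varrho}(\rho)=\rho^{(p-1)/2}\chi_0(\rho/\varrho)$, where $\chi_0$ is smooth, vanishes near $0$ and equals $1$ on $[1,\infty)$. The function $g_{p,\varrho}(u^2)u$ is continuous in $(p,\varrho)$ with values in $C^1_{loc}$, up to the pure power at $\varrho=0$. The implicit function theorem in $L^2\cap C_0$ gives solutions $\phi_{p,\varrho}$ for $(p,\varrho)$ near $(p_0,0)$. They satisfy (H2), and $\phi,\xi$ depend continuously on the parameters.

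On a large ball, positivity and (H1) persist by continuity and (2.1). Outside the ball $g<1$, so $\phi>0$ by the maximum principle. There $r^{d-1}\phi'$ is increasing, and it stays negative because $\phi\to0$.

By (3.1) and the intermediate value theorem, for small $\varrho>0$ some $p$ near $p_0$ satisfies (H3). We finally cut off $g_{p,\varrho}$ above $\phi(0)^2+1$. ∎

### 3.2 Deformation of the profile and spectral analysis

Let $\phi$ be a critical ground state and let $\varphi$ be smooth, radial and compactly supported. We prescribe the profile $\phi_\varsigma:=\phi+\varsigma\varphi$ and define $g_\varsigma$ by
$$g_\varsigma(\phi_\varsigma^2):=1-\Delta\phi_\varsigma/\phi_\varsigma .$$
By (H1), for small $\varsigma$ the map $z\mapsto\phi_\varsigma^2$ is a diffeomorphism of $[0,\infty)$ onto $(0,\phi_\varsigma(0)^2]$. If the support of $\varphi$ is close enough to the origin, we can extend $g_\varsigma$ so that $g_\varsigma-g\to0$ in $C_c^\infty(I)$ as $\varsigma\to0$. The linearized operators
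$$L_-=-\Delta+\frac{\Delta\phi_\varsigma}{\phi_\varsigma},\qquad L_+=-\Delta+Q_\varsigma,\qquad Q_\varsigma:=\frac{\partial_z\Delta\phi_\varsigma}{\partial_z\phi_\varsigma},$$
are *analytic* in $\varsigma$, although $g$ is only smooth.

Let $\mathfrak c(\varsigma):=\langle L_+^{-1}\phi_\varsigma,\phi_\varsigma\rangle$. Then $\mathfrak c(0)=0$ and
$$\mathfrak c'(0)=2\langle\xi,\varphi\rangle-\int\xi^2\,\frac{\partial_z\Delta\varphi-Q_0\partial_z\varphi}{\partial_z\phi}\,dx .$$
Take $\varphi=\pm\varphi_1(z/\varrho)$, with $\varphi_1\in C_c^\infty([0,\infty))$ convex and nonzero. Up to $O(\varrho^{\nu-1})$, the derivative $\mathfrak c'(0)$ is a fixed nonzero multiple of
$$\varrho^{\nu-2}\xi(0)^2\int_0^\infty\big(z\varphi_1'''+(\nu+1)\varphi_1''\big)z^{\nu-1}dz=\varrho^{\nu-2}\xi(0)^2\int_0^\infty\varphi_1''z^{\nu-1}dz\ne0 .$$
We fix a small $\varrho$ and the sign so that $\mathfrak c'(0)<0$.

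On functions $a\cos n\tau-ib\sin n\tau$, the linearization of (1.3) at $\phi_\varsigma$ acts as $\mathsf H_{n\omega}$, where
$$\mathsf H_E(a,b):=(L_+a-Eb,\ L_-b-Ea).$$

**Proposition 3.2 (Slow mode and non-resonance).** *Let $N\ge2$. For all small $\varsigma>0$ outside a countable set there is $\lambda\in(0,\frac1{2N})$, tending to $0$ with $\varsigma$, with the following properties.*

*(i) The kernel of $\mathsf H_\lambda$ is spanned by one pair $(a,b)$, with $a(0)\ne0$ and $\langle a,b\rangle>0$. The operators $\mathsf H_{n\lambda}$, $2\le n\le N$, are injective in $L^2$.*

*(ii) Let $1-\lambda<\kappa^2<1$ and $n\ge1$. If $(\tilde a,\tilde b)\in L^1(e^{\kappa|x|}dx)$ and $\mathsf H_{n\lambda}(\tilde a,\tilde b)=(C\delta,0)$ for some constant $C$, then $(\tilde a,\tilde b)=0$.*

*Proof.* **Step 1) The eigenvalue.** The kernel of $\mathsf H_E$ is described by $a=EL_+^{-1}b$ and $(L_--E^2L_+^{-1})b=0$. Since $\phi_\varsigma>0$, we have $L_-\ge0$, and $0$ is a simple isolated eigenvalue. For small $(e,\varsigma)$, the operator $L_--eL_+^{-1}$ therefore has exactly one eigenvalue near $0$. We write it as $-e\,\mathfrak f(e,\varsigma)/\|\phi_\varsigma\|_{L^2}^2$, with $\mathfrak f$ analytic. Perturbation theory to second order gives
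$$\mathfrak f(0,\varsigma)=\mathfrak c(\varsigma),\qquad\partial_e\mathfrak f(0,0)=\langle L_-^{-1}\xi,\xi\rangle>0 ;$$
compare [4]. So $\mathfrak f(\cdot,\varsigma)$ has a unique small zero $\lambda(\varsigma)^2$. It is analytic in $\varsigma$ and positive for small $\varsigma>0$.

As $\varsigma\to0$ we may take $b\to\phi$ and $a/\lambda\to\xi$ uniformly, so $a(0)\ne0$. Also $\lambda\langle a,b\rangle=\langle L_-b,b\rangle>0$, because $L_-b=\lambda a\ne0$. This proves (i).

**Step 2) The fastest decaying solution.** In the unknown $\mathbf e=(a+b,a-b)$, the equation $\mathsf H_E(a,b)=0$ reads
$$\mathrm{diag}(-\Delta+1-E,\,-\Delta+1+E)\,\mathbf e=\mathsf W\mathbf e ,$$
where the matrix $\mathsf W=O(e^{-|x|})$ is analytic in $\varsigma$. For $E\ge0$, let $G_E$ be the Green function of $-\Delta+1+E$, and let $\sqrt{1+E}<\kappa'<\sqrt{1+E}+1$. We solve
$$\mathbf e=(0,G_E)+\tilde{\mathbf e},\qquad\tilde{\mathbf e}=\mathrm{diag}(\mathcal V_{E-1},\mathcal V_{-E-1})\,\mathsf W\mathbf e\in L^1(e^{\kappa'|x|}dx).$$
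This is a Volterra equation with integrable kernel. It has a unique solution, analytic in $(E,\varsigma)$. We obtain a nonzero solution $(a_E,b_E)$ on $r>0$ and an analytic function $D(E,\varsigma):=\int a_E\phi_\varsigma\,dx$.

At $E=\varsigma=0$ we have $a_0\ne0$ and $L_+a_0=C'\delta$, where $C'\ne0$ by (H2). Hence $D(0,0)=C'\xi(0)\ne0$. For each $n$, the function $\varsigma\mapsto D(n\lambda(\varsigma),\varsigma)$ is analytic on a fixed interval $(0,\varsigma_0)$ and has a nonzero limit at $0$. We discard the zeros of all these functions, which form a countable set.

**Step 3) Proof of (ii).** Let $E=n\lambda$. The limiting exponents of the radial system are $\pm\sqrt{1+E}$ and $\pm\sqrt{1-E}$. One has real part less than $-\kappa$, and the others have real part greater than $-\kappa$. Exponential dichotomies persist under perturbations vanishing at infinity [5]. So the solutions that decay at the rate $\kappa$ form a line, and $(\tilde a,\tilde b)$ is a multiple of $(a_E,b_E)$.

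Pairing $L_-\tilde b=E\tilde a$ with $\phi_\varsigma$ gives $\int\tilde a\phi_\varsigma=0$. Since $D(E,\varsigma)\ne0$, the multiple is zero. ∎

From now on we fix such $\varsigma$ and $\kappa$, and write $g,\phi$ for $g_\varsigma,\phi_\varsigma$. We set $\rho_*:=\phi(0)^2\in I$ and normalize $2\phi(0)a(0)=1$.

### 3.3 The approximate breather

**Lemma 3.3.** *For small $\epsilon>0$ there are $\omega=\lambda+O(\epsilon)$ and a reversible trigonometric polynomial*
$$v^\epsilon=\phi+\epsilon(a\cos\tau-ib\sin\tau)+O(\epsilon^2e^{-|x|/2}),$$
*the expansion holding with all derivatives, such that $\|Pv^\epsilon-g(|v^\epsilon|^2)v^\epsilon\|_k\lesssim\epsilon^{N+1}$ for every $k$.*

*Proof.* Project (1.3) onto the harmonics $|n|\le N$. We work with reversible trigonometric polynomials of degree $N$, with coefficients in Sobolev spaces of high order and weight $e^{\mathsf r/2}$.

At $(\phi,\lambda)$ the linearization is $L_+\oplus\mathsf H_\lambda\oplus\dots\oplus\mathsf H_{N\lambda}$. Since $1-N\lambda>\frac14$, it is Fredholm of index zero and has the same kernel as in $L^2$. By Proposition 3.2(i) this kernel is one-dimensional, and $\langle a,b\rangle\ne0$ is the transversality condition with respect to $\omega$. The Crandall–Rabinowitz theorem [6] gives a smooth branch $(v^\epsilon,\omega)$. By elliptic regularity it is smooth in $\epsilon$ in all the weighted Sobolev norms.

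By induction on $j$, the Taylor coefficient of $\epsilon^j$ in $v^\epsilon$ has degree at most $j$ in $\tau$, because the linearization is invertible on the harmonics $2,\dots,N$. The error consists of the harmonics $|n|>N$ of $g(|v^\epsilon|^2)v^\epsilon$. As $g(0)=0$, it is $O(\epsilon^{N+1}e^{-3|x|/2})$ with all derivatives. ∎

## 4. The nonlinear functional and the radiation operator

Fix $\chi_*\in C_c^\infty(I)$ equal to $1$ near $\rho_*$. The unknown is $U=(W,\mathfrak g)$, with $W$ reversible and $\mathfrak g:I\to\mathbb R$. We set
$$v:=v^\epsilon+W,\qquad G:=g+\chi_*\mathfrak g,\qquad\Phi(U):=Pv-G(|v|^2)v .$$
The derivative is
$$\Phi'(U)(w,\hat{\mathfrak g})=\mathcal Lw-(\chi_*\hat{\mathfrak g})(|v|^2)v,$$
where
$$\mathcal L:=P-V,\qquad Vw:=G(|v|^2)w+2G'(|v|^2)\mathrm{Re}(\bar vw)v .$$

**Definition 4.1.** Let $\theta\ge\epsilon^{-3}$. We call $U$ *$\theta$-admissible* if $\|U\|_j\le A_j\epsilon^3\theta^{(j-\sigma)_+}$ for all $j$.

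Here $\sigma=\sigma(d)\ge5$ is fixed in Lemma 6.1, and $A_j$ is twice the constant in the first bound of (2.2) for $k=\sigma$. Until the end of Section 6, $U$ is $\theta$-admissible and $\epsilon$ is small, independently of $\theta$ and $U$.

By the chain rule, the derivatives of order $j$ in $(c,\mathsf r)$ of $v$ and of the coefficients of $V$ are $O(\theta^{(j+3-\sigma)_+})$. Moreover, for $\|H\|_4\le1$,
$$\|\Phi(U)\|_j\lesssim\theta^j,\qquad\|\Phi'(U)H\|_0\lesssim\|H\|_4,\qquad\|\Phi(U+H)-\Phi(U)-\Phi'(U)H\|_0\lesssim\|H\|_4^2 . \tag{4.1}$$

**Lemma 4.2 (The free equation).** *Let $s\ge0$, $h\in X^s$ and $F_-\in H^s$. There is a unique pair $(w,F_+)\in X^0\times L^2$ with $Pw=h+(F_++F_-)\delta$. It satisfies*
$$\|F_+\|_{H^s}\lesssim\|h\|_{X^s},\qquad\|w\|_{X^{s+1/2}}\lesssim\|h\|_{X^s}+\|F_-\|_{H^s}.$$

*Proof.* For $n\ge1$ we apply Lemma 2.2 with $E=n\omega-1$ and $\kappa_0=\sqrt{1-\omega}<\kappa$. Its kernel bounds are uniform in $n$, so they apply to $H^s$-valued functions.

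For $n\le0$ the Green function is $\int_0^\infty e^{-t(1+|n|\omega)}p_t(x)\,dt$, where $p_t$ is the heat kernel. After multiplication by $\langle n\rangle^{1/2}$, it is bounded uniformly in $n$ by a constant times $\int_0^\infty(1+t^{-1/2})e^{-t}p_t\,dt$. This function belongs to $L^1(e^{\kappa|x|}dx)$ because $\kappa<1$. ∎

Let $L^2_0$ be the space of real even functions in $L^2(\mathbb T)$ with zero mean.

**Lemma 4.3 (Radiation operator).** *For each reversible $H\in Y$ there are a unique reversible $w\in X^{1/2}$ and a unique $\mathcal RH\in L^2_0$ such that*
$$\mathcal Lw+(\mathcal RH)\delta=H .$$
*They satisfy $\|w\|_{X^{1/2}}+\|\mathcal RH\|_{L^2}\lesssim\|H\|_Y$.*

*Proof.* For $V=0$ this follows from Lemma 4.2. The harmonics $n\ge1$ determine $(\mathcal RH)_+$, hence $\mathcal RH$, and one then solves for $w_-$. Write this solution as $w=T_\omega H$. In general we must invert $1-T_\omega V$ on the reversible part of $X^0$.

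We have $V=V^0+O(\epsilon)$, where $V^0$ is the time-independent potential of $\phi$. The operator $T_\omega V^0$ preserves each pair of harmonics $\pm n$, and its restriction to $|n|>n_0$ has norm $O(n_0^{-1/2})$. Each block is continuous in $\omega$. Each block is also compact, since $V^0$ decays exponentially and $T_\omega$ gains a derivative in $x$.

For $\omega=\lambda$, all blocks of $1-T_\omega V^0$ are injective, by (H2) for $n=0$ and by Proposition 3.2(ii) for $n\ge1$. So $1-T_\omega V$ is invertible, uniformly for small $\epsilon$. ∎

In particular, $\mathcal R(\psi\delta)=\psi$ for $\psi\in L_0^2$. Also $\mathcal R\mathcal Lw=0$ whenever $w\in X^{1/2}$ is reversible and $\mathcal Lw\in Y$.

## 5. The nonlinearity as a point source

### 5.1 Inner variables

Define $\rho_c$ and $\epsilon'$ by $|v(0,0)|^2=\rho_c+\epsilon'$ and $|v(\pi,0)|^2=\rho_c-\epsilon'$. Then $\rho_c=\rho_*+O(\epsilon^2)$ and $\epsilon'=\epsilon+O(\epsilon^2)$. We put
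$$\ell^2:=\frac{\epsilon}{|\partial_z(\phi^2)(0)|},\qquad y:=\frac x\ell,\qquad\zeta:=|y|^2,\qquad q:=\frac{|v|^2-\rho_c}{\epsilon'} .$$
By Lemma 3.3, on bounded sets of $(c,\zeta)$,
$$q=c-\zeta+O(\epsilon)\quad\text{in }C^{\sigma-2}, \tag{5.1}$$
and the derivatives of $q$ of order $j$ are $O(\theta^{(j+2-\sigma)_+})$. Moreover $q<-2$ for all $\zeta\ge4$. For bounded $\zeta$ this follows from (5.1), and for large $\zeta$ from (H1) and $|v|^2=\phi^2+O(\epsilon)$.

We write $q_0:=q|_{\zeta=0}$ and $\beta:=-q_\zeta|_{\zeta=0}$. As a function of $c$, $q_0$ is a diffeomorphism of $[-1,1]$. We fix a smooth cut-off $\chi(\zeta)$, equal to $1$ on $[0,4]$ and supported in $[0,9)$.

### 5.2 Oscillating sources

In this subsection we regard $v$ as $\mathbb R^2$-valued, and $\mathsf J$ is the real matrix of multiplication by $-i$. Thus
$$\mathcal L_y:=\ell^2\mathcal L=-\Delta_y+\ell^2(\omega\mathsf J\partial_\tau+1-V)$$
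has real coefficients. We extend it to $\mathbb C^2$-valued functions and denote the new imaginary unit by $\mathrm i$. Powers are principal branches.

We write $f\in\mathcal T^j$ if $|\partial_\tau^kf|\lesssim\theta^j(\theta m_\theta)^k$ for all $k$. Then $\mathcal T^j\mathcal T^{j'}\subset\mathcal T^{j+j'}$ and $\partial_\tau\mathcal T^j\subset\mathcal T^{j+1}$. By (5.1) and Lemma 2.1, uniformly for $\zeta\le9$,
$$\tfrac12\le-q_\zeta\le2,\qquad\partial_\zeta^j(q_\tau,q_\zeta,v,V)\in\mathcal T^j . \tag{5.2}$$

**Lemma 5.1.** *Assume (5.2) for some $\theta\ge1$, and put $\mathsf A:=\ell^2\omega q_0'\mathsf J/(4\beta)$, where $q_0'=\partial_\tau q_0$. There are $\mathbb R^2$-valued functions $f_j\in\mathcal T^j$, with $f_0=(\pi/\beta)^\nu e^{\mathsf A}v(\tau,0)$, having the following property. For each $M$ there is $J$ such that, for $|\Lambda|\ge\theta^{17/16}$,*
$$(\mathrm i\Lambda)^\nu e^{\mathrm i\Lambda q}\chi v=e^{\mathrm i\Lambda q_0}\sum_{j=0}^J(\mathrm i\Lambda)^{-j}f_j\,\delta(y)+\mathcal L_yw_\Lambda+r_\Lambda,\qquad\|r_\Lambda\|_{L^1_yH^M_\tau}\lesssim|\Lambda|^{-M}. \tag{5.3}$$
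*The functions $w_\Lambda,r_\Lambda$ are supported in $\zeta\le9$, and $\|w_\Lambda\|_{L^1_yH^1_\tau}$ grows at most polynomially in $\Lambda$. For fixed $M$, the bounds on $r_\Lambda$ and on $\sup|f_j|$, $j\le J$, use only a number of derivatives in (5.2) that depends on $M$ and $d$.*

*Proof.* We take $\Lambda>0$; the other case follows by conjugation. Let $\mathsf h:=(\mathrm i\Lambda)^{-1}$ and $\eta:=1/51$, so that $\theta\le\Lambda^{1-3\eta}$. Set
$$\mathcal N:=e^{-\mathrm i\Lambda q}\mathcal L_ye^{\mathrm i\Lambda q}=-4\zeta(\partial_\zeta+\mathrm i\Lambda q_\zeta)^2-4\nu(\partial_\zeta+\mathrm i\Lambda q_\zeta)+\ell^2\big(\omega\mathsf J(\partial_\tau+\mathrm i\Lambda q_\tau)+1-V\big).$$
We pass to the variable $s:=\mathrm i\Lambda\beta\zeta$. Taylor expansion of the coefficients at $\zeta=0$ gives
$$\mathcal N\sim4\beta\mathsf h^{-1}\Big(\mathcal M+\sum_{j\ge1}\mathsf h^j\mathcal M_j\Big),\qquad\mathcal M:=\mathsf A-s(\partial_s-1)^2-\nu(\partial_s-1).$$
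Each $\mathcal M_j$ is a combination of $s^k$ with $k\le j+1$ and of $s^k\,s\partial_s$ with $k\le j$, with real coefficients in $\mathcal T^j$. In addition, $\mathcal M_1$ contains $\partial_\tau$ with a coefficient in $\mathcal T^0$.

**Step 1) The model equation.** For an entire function $\mathsf k(\alpha)$ with Taylor coefficients in $\mathbb R^2$, put
$$[\mathsf k](s):=\int_1^{1-\mathrm i\infty}e^{-(t-1)s}\,t^{\nu-2}\,\mathsf k(1/t)\,dt .$$
On the vertical path of integration $(t-1)s\ge0$. So the integral converges and is $O(1+|s|^{1/2-\nu})$, which is locally integrable in $y$.

Let $\mathcal B$ be the class of sums $\mathsf p(s)+[\mathsf k](s)$, with $\mathsf p$ a real polynomial. Integration by parts gives
$$\begin{aligned}s[\mathsf k]&=\mathsf k(1)+[(\nu-2)\alpha\mathsf k-\alpha^2\mathsf k'],\\ s\partial_s[\mathsf k]&=-\big[\mathsf k+(1-\alpha)((\nu-2)\mathsf k-\alpha\mathsf k')\big],\\ \mathcal M[\mathsf k]&=[\mathsf k'+\mathsf A\mathsf k]-\mathsf k(1).\end{aligned}$$
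Hence $s$ and $s\partial_s$ preserve $\mathcal B$.

The equation $\mathcal MB=\mathsf p+[\tilde{\mathsf k}]$ can be solved in $\mathcal B$. Since $\mathcal Ms^j=-s^{j+1}+$ lower powers, we first reduce $\mathsf p$ to a constant $\mathsf p_0$. We then solve the linear ODE $\mathsf k'+\mathsf A\mathsf k=\tilde{\mathsf k}$ with $\mathsf k(1)=-\mathsf p_0$.

As $s\to0$ we have $s^\nu\partial_s[\mathsf k]\to-\Gamma(\nu)\mathsf k(0)$. Computing the flux through small spheres, we see that the distribution $-\Delta_y[\mathsf k]$ contains the term
$$4\pi^\nu(\mathrm i\Lambda\beta)^{1-\nu}\mathsf k(0)\,\delta(y). \tag{5.4}$$

**Step 2) The inner region.** We solve $\mathcal NB=v$ on $\zeta>0$ order by order in $\mathsf h$, with
$$B=\sum_{j\le J}\mathsf h^{j+1}\big(\mathsf p_j+[\mathsf k_j]\big).$$
By Step 1 and induction, $\deg\mathsf p_j\le2j$. The coefficients of $\mathsf p_j$, and $\mathsf k_j(\alpha)$ locally uniformly in $\alpha$, belong to $\mathcal T^j$. The first term is $\mathsf p_0=0$, $\mathsf k_0=-(4\beta)^{-1}e^{(1-\alpha)\mathsf A}v(\tau,0)$.

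Let $\chi_1:=\chi(\Lambda^{1-\eta}\zeta)$. On its support $|s|\lesssim\Lambda^\eta$, so each order gains a factor $\theta\langle s\rangle^2/\Lambda\lesssim\Lambda^{-\eta}$. By Taylor's formula, for $\zeta>0$,
$$|\chi_1(\mathcal NB-v)|\lesssim\Lambda^{1-\eta J}(1+|s|^{1/2-\nu}).$$
Each $\tau$-derivative, including those falling on the phase, costs at most $\Lambda$. For large $J$ this term therefore goes into $r_\Lambda$.

By (5.4), the singular part of $(\mathrm i\Lambda)^\nu\mathcal L_y(e^{\mathrm i\Lambda q}\chi_1B)$ is the opposite of the Dirac term in (5.3), with
$$f_j:=-4\pi^\nu\beta^{1-\nu}\mathsf k_j(0).$$

**Step 3) The outer region.** What is left is $(\mathrm i\Lambda)^\nu e^{\mathrm i\Lambda q}\mathsf b$, where $\mathsf b:=(\chi-\chi_1)v-[\mathcal N,\chi_1]B$. The amplitude $\mathsf b$ is supported in $\Lambda^{\eta-1}\le\zeta<9$. It is bounded by a power of $\Lambda$, and each derivative in $(\tau,\zeta)$ costs at most $\Lambda^{1-\eta}$.

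On such amplitudes, the operator $\mathsf b\mapsto\mathsf b-\mathcal N\big(\mathsf b/(4\Lambda^2\zeta q_\zeta^2)\big)$ gains a factor $\Lambda^{-\eta}$. Indeed, each of its terms contains a factor $\Lambda^{-1}\partial_\zeta$ or $(\Lambda\zeta)^{-1}$. After finitely many iterations the remainder satisfies the bound required of $r_\Lambda$. ∎

### 5.3 The counterterm

Let $\psi\in L^2_0$. We define $\Psi$ on $[-1,1]$ by $\Psi(q_0(\tau))=\psi(\tau)$. We extend it by Stein's operator and a cut-off to a function supported in $[-2,2]$. Then $\|\Psi\|_{L^2}\lesssim\|\psi\|_{L^2}$.

Let $D^\nu$ be the Fourier multiplier with symbol $(\mathrm i\Lambda)^\nu$, and let $\gamma:=D^\nu\Psi$. This is the Riemann–Liouville derivative. For smooth $\psi$, the function $\gamma$ is real and smooth, it vanishes on $(-\infty,-2]$, and
$$\int_{\mathbb R^d}\gamma(p-|y|^2)\,dy=\pi^\nu\Psi(p). \tag{5.5}$$
For such $\psi$ we define
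$$S\psi:=\ell^{-d}\gamma(q)v=\ell^{-d}\gamma(q)\chi v,\qquad\hat{\mathfrak g}(\rho):=-\ell^{-d}\gamma\big((\rho-\rho_c)/\epsilon'\big). \tag{5.6}$$
Since $\chi_*\hat{\mathfrak g}=\hat{\mathfrak g}$ on the range of $|v|^2$, we have $\Phi'(U)(w,\hat{\mathfrak g})=\mathcal Lw+S\psi$.

Given $L\ge\theta^{17/16}$, we split $\Psi=\Psi^{lo}+\Psi^{hi}$ into the frequencies $|\Lambda|<L$ and $|\Lambda|\ge L$, and split $\gamma$ accordingly. We integrate (5.3) against the Fourier transform of $\Psi^{hi}$ and take reversible parts. This gives
$$S\psi=S^{lo}+r+F\delta+\mathcal Lw,\qquad S^{lo}:=\ell^{-d}\gamma^{lo}(q)\chi v,\qquad F:=\sum_{j\le J}f_j\psi_j, \tag{5.7}$$
with $w\in X^1$ and $\psi_j:=(D^{-j}\Psi^{hi})(q_0)$. By the Cauchy–Schwarz inequality, for $M\ge1$,
$$\|r\|_{X^M}\lesssim L^{\frac12-M}\|\psi\|_{L^2},\qquad\|\psi_j\|_{L^2}\lesssim L^{\frac12-j}\|\psi\|_{L^2}. \tag{5.8}$$
For $j=0$ we used the first of the identities
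$$\psi_0=\psi-\Psi^{lo}(q_0),\qquad\partial_\tau\psi_j=q_0'\psi_{j-1}\quad(j\ge1). \tag{5.9}$$
Consequently $\mathcal A:=\mathcal RS$ extends by density to a bounded operator on $L_0^2$. For every choice of $L$ and $M$,
$$\mathcal A\psi=\mathcal R(S^{lo}+r+F\delta)\qquad\text{for all }\psi\in L^2_0. \tag{5.10}$$

## 6. Right inverse of the linearized operator

We first find the counterterm in $L^2$ and then estimate its derivatives.

**Lemma 6.1.** *For $\sigma=\sigma(d)$ large and $\epsilon$ small, $\mathcal A$ is invertible on $L^2_0$ and $\|\mathcal A^{-1}\|\lesssim1$.*

*Proof.* The bounds (5.2) hold uniformly with $\theta$ replaced by $1$ for derivatives of order at most $\sigma-4$. We fix $\sigma$ so large that this suffices for Lemma 5.1 with $M=1$. Then (5.8) and (5.10) hold with $M=1$ for every $L\ge1$.

Let $\psi$ be smooth with $\|\psi\|_{L^2}=1$, and let $f_*:=\pi^\nu\phi(0)$. Errors below are measured in $L^2(\mathbb T)$. Since $f_0=f_*+O(\epsilon)$,
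$$F=f_*\big(\psi-\Psi^{lo}(q_0)\big)+O(L^{-1/2})+O_L(\epsilon).$$

Let $k:=\gamma^{lo}(q)\chi v$. By Lemma 2.2 with $E=0$, we can write $k=(\int k\,dy)\delta-\Delta_yw$, where $w$ is supported in $\zeta\le9$ and $\|w\|_{L^1_yH^1_\tau}=O_L(1)$. Replacing $-\Delta_y$ by $\mathcal L_y$ costs $O_L(\epsilon)$. Hence
$$\mathcal RS^{lo}=\mathcal R\big((\textstyle\int k\,dy)\,\delta\big)+O_L(\epsilon).$$

By (5.1), $\int k\,dy=\phi(0)\int\gamma^{lo}(q_0-\zeta)\chi\,dy+O_L(\epsilon)$. We write $\gamma^{lo}=\gamma-\gamma^{hi}$. We use (5.5) for $\gamma$, and the Fresnel formula $\int e^{-\mathrm i\Lambda\zeta}\chi\,dy=\pi^\nu(\mathrm i\Lambda)^{-\nu}+O(|\Lambda|^{-\infty})$ for $\gamma^{hi}$. This yields
$$\textstyle\int k\,dy=f_*\Psi^{lo}(q_0)+O(L^{-1/2})+O_L(\epsilon).$$

Altogether $\mathcal A\psi=f_*\psi+O(L^{-1/2})+O_L(\epsilon)$. We choose $L$ large and then $\epsilon$ small. ∎

**Lemma 6.2 (Almost locality in time).** *Let $\vartheta\ge\theta$, and let $Z_k$ be defined with $\vartheta$. Let $f_j$ be as in (5.7), and let $\psi_0,\dots,\psi_J\in L^2$ be real functions with $\partial_\tau\psi_j=q_0'\psi_{j-1}$ for $j\ge1$. Suppose that $w\in X^{1/2}$, $h\in X^k$ and*
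$$\mathcal Lw=h-F\delta,\qquad F=\sum_{j\le J}f_j\psi_j .$$
*Then $w\in X^{k+1/2}$, $\psi_0\in H^k$, and*
$$\|Z_kw\|_{X^0}+\|Z_k\psi_0\|_{L^2}\lesssim\vartheta^{1/3}\|w\|_{X^0}+\sum_{j\le J}\vartheta^j\|\psi_j\|_{L^2}+\sum_{j\le k}\|Z_jh\|_{X^0}. \tag{6.1}$$

*Proof.* **Step 1) Regularity.** Suppose $w\in X^{s+1/2}$ and $\psi_0\in H^s$, with $s+\frac12\le k$. Lemma 4.2 gives $F_+\in H^{s+1/2}$. Since $\psi_j\in H^{s+1}$ for $j\ge1$, we get $(f_0\psi_0)_+\in H^{s+1/2}$.

The function $f_0$ is smooth and does not vanish, and its commutator with the projection is smoothing. So $(\psi_0)_+\in H^{s+1/2}$. As $\psi_0$ is real, $\psi_0\in H^{s+1/2}$, and Lemma 4.2 gives $w\in X^{s+1}$. We iterate from $s=0$.

**Step 2) The commutator.** Write $m=m_\vartheta$, $\mu=\vartheta^{-1/3}\le m$ and $w_k=Z_kw$. Let $\mathsf R$ be the right-hand side of (6.1), and set
$$N_k:=\mu^{-1}\|w_k\|_{X^0}+\|Z_k\psi_0\|_{L^2}.$$
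We prove $N_k\lesssim\mathsf R$ by induction. The case $k=0$ is trivial. For $k\ge1$,
$$Pw_k=H_k-(Z_kF)\delta,\qquad H_k:=Z_k(h+Vw)+ik\omega\frac{m'}mw_k .$$
Since $|m'/m|\le\mu^{-1}$ and the $Z_jV$ are bounded, $\|H_k\|_{X^0}\lesssim\mu^{-1}\|w_k\|_{X^0}+\mathsf R$.

The function $q_0'$ is $\sin\tau$ times an element of $\mathcal T^0$, and $\vartheta m^2\ge1$. Hence $|Z_jq_0'|\lesssim m$ for all $j$. It follows that, for $j,l\ge1$,
$$\vartheta^j\|Z_l\psi_j\|_{L^2}\lesssim\sum_{l'<l}\vartheta^{j-1}\|Z_{l'}\psi_{j-1}\|_{L^2}.$$
Iterating this and using $f_j\in\mathcal T^j$, we obtain $\|Z_kF-f_0Z_k\psi_0\|_{L^2}\lesssim\mathsf R$.

One integration by parts shows that the mean of $Z_k\psi_0$ is $O(N_{k-1})$. Since $Z_k\psi_0$ is real and $f_0=f_*+O(\epsilon)$, we have
$$\|Z_k\psi_0\|_{L^2}\lesssim\|(f_0Z_k\psi_0)_+\|_{L^2}+\mathsf R .$$
The two bounds of Lemma 4.2, used in this order, now give
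$$\|Z_k\psi_0\|_{L^2}+\|w_k\|_{X^{1/2}}\lesssim\mu^{-1}\|w_k\|_{X^0}+\mathsf R . \tag{6.2}$$

**Step 3) Absorption.** We have the identity
$$w_k=\partial_\tau\big((\vartheta m)^{-1}w_{k-1}\big)+k\,m'\vartheta^{-1}m^{-2}w_{k-1},$$
where $(\vartheta m)^{-1}\le\mu^2$ and $\vartheta^{-1}m^{-2}\le1$. We use it for the harmonics $|n|\le T\mu^{-2}$, with $T\ge1$, and we use the $X^{1/2}$ norm for the others. This gives
$$\mu^{-1}\|w_k\|_{X^0}\le T^{-1/2}\|w_k\|_{X^{1/2}}+CT\,N_{k-1}.$$
For $T$ large, this and (6.2) imply $N_k\lesssim\mathsf R$. ∎

**Theorem 6.3 (Right inverse).** *There is $C_0=C_0(d)$ with the following property. Let $U$ be $\theta$-admissible, and let $h$ be reversible with $\|h\|_k<\infty$ for all $k$. Then there is $H=(w,\hat{\mathfrak g})$ with $\Phi'(U)H=h$ such that, for each $k$ and some $k'=k'(k,d)$,*
$$\|H\|_k\lesssim\theta^{C_0+17k/9}\,\|h\|_{k',\theta}. \tag{6.3}$$

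*Proof.* Set
$$\theta_1:=\theta^{17/16},\qquad\theta_2:=\theta_1^{4/3},\qquad\theta_3:=\theta_2^{4/3}=\theta^{17/9}.$$
Since $\theta\ge\epsilon^{-3}$, we have $\theta_2/\epsilon\le\theta_3$. We write $A\preceq B$ for $A\lesssim\theta^CB\,\|h\|_{k',\theta}$, where $C$ depends only on $d$, while $k'$ may depend on the number of derivatives in $A$. By Lemma 2.1, $\|Z_kh\|_{X^0}\preceq1$ for $\vartheta\in\{\theta_1,\theta_2\}$.

**Step 1) The counterterm.** Let $\psi:=\mathcal A^{-1}\mathcal Rh$, so that $\|\psi\|_{L^2}\preceq1$. Fix $k\ge1$ and use (5.10) with $L=\theta_1$ and $M=k$. By Lemma 4.3 there is $w'$ with
$$\mathcal Lw'=h-S^{lo}-r-F\delta,\qquad\|w'\|_{X^{1/2}}\preceq1 .$$
We take $\vartheta=\theta_1$. The derivatives of order $j$ of $\gamma^{lo}$ and $\Psi^{lo}$ are $\preceq\theta_1^j$. By the chain rule and Lemma 2.1, $\|Z_jS^{lo}\|_{X^0}\preceq1$ and $\|Z_j\Psi^{lo}(q_0)\|_{L^2}\preceq1$.

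Lemma 6.2, (5.8) and (5.9) now show that $\psi\in H^k$ and $\|Z_k\psi\|_{L^2}\preceq1$. This holds for every $k$. So $\psi$ is smooth, and $|\partial_c^k\psi|\preceq\theta_2^k$ by Lemma 2.1.

We compose with the inverse of $c\mapsto q_0$, extend, and apply $D^\nu$. This gives $\|\gamma\|_{C^k}\preceq\theta_2^k$. By (5.6),
$$\|\hat{\mathfrak g}\|_k\preceq\theta_3^k,\qquad|\partial_c^k\partial_z^jS\psi|\preceq\theta_2^k\theta_3^j . \tag{6.4}$$

**Step 2) Time derivatives of $w$.** Since $\psi$ is smooth, $\mathcal R(h-S\psi)=0$. Lemma 4.3 gives $w$ with $\mathcal Lw=h-S\psi$, that is, $\Phi'(U)(w,\hat{\mathfrak g})=h$.

We apply Lemma 6.2 again, now with $\vartheta=\theta_2$ and $F=0$. By (6.4) and Lemma 2.1, the functions $w_k=Z_kw$ satisfy $\|w_k\|_{X^0}\preceq1$ for all $k$.

**Step 3) Space derivatives of $w$.** As $L^2_\tau$-valued functions, the $w_k$ solve
$$\Delta w_k=-i\omega\vartheta m_\vartheta\,w_{k+1}+w_k-\sum_{j\le k}\binom kj(Z_jV)w_{k-j}-Z_k(h-S\psi).$$
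The coefficients on the right are $O(\theta_2)$, and each of their space derivatives costs at most $\theta$. At most $d$ applications of the interior $L^p$ estimates for $\Delta$ give $\sup_{|x|\le2}\|w_k\|_{L^2_\tau}\preceq1$ for all $k$.

Formula (2.1) and induction on $j$ then give $\sup_{|x|\le2}\|\partial_z^jw_k\|_{L^2_\tau}\preceq\theta_3^j$. On $|x|\ge1$ the equation is a regular ODE in $r$. Interpolation on unit intervals and the same induction bound $\partial_r^jw_k$ there by $\preceq\theta_3^j$, in the norm of $X^0$.

Finally we apply the second bound of Lemma 2.1 at each $x$. Each $\partial_c$ costs $\theta_2^{4/3}=\theta_3$, so $\|w\|_k\preceq\theta_3^k$. ∎

## 7. Proof of Theorem 1.1 and Corollary 1.2

Let $k_0:=\max(\sigma,K+2)$. We fix an integer $\mathsf a$ such that
$$0.08\,\mathsf a\ge2C_0+17,\qquad0.99\,\mathsf a\ge C_0+2k_0+2, \tag{7.1}$$
and we set $N:=3\mathsf a$. These numbers depend only on $d$ and $K$. We then choose $\varsigma$ in Proposition 3.2 so small that $\lambda$, $\|g_\varsigma-g\|_{C^K}$ and $\|\phi_\varsigma-\phi\|_{L^\infty}$ are less than $\varepsilon_0/2$.

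**Theorem 7.1 (Nash–Moser).** *For small $\epsilon$ there is $U$ with $\Phi(U)=0$, $\|U\|_{k_0}\lesssim\epsilon^3$, and $\|U\|_k<\infty$ for all $k$.*

*Proof.* Set $\theta_0:=\epsilon^{-3}$, $\theta_{n+1}:=\theta_n^{1.9}$ and $U_0:=0$. If $U_n$ is $\theta_n$-admissible, let $H_n$ be the solution of $\Phi'(U_n)H_n=\Phi(U_n)$ given by Theorem 6.3, and put
$$U_{n+1}:=U_n-\Pi_{\theta_{n+1}}H_n,\qquad e_n:=\|\Phi(U_n)\|_0 .$$

**Step 1) Convergence.** We prove by induction that
$$e_n\le\theta_n^{-\mathsf a},\qquad\|H_j\|_{k_0}\le\theta_j^{-1}\quad\text{for }j<n. \tag{7.2}$$
For $n=0$ this follows from Lemma 3.3.

Assume (7.2). Since $\sum\theta_j^{-1}\le2\epsilon^3$, the bounds (2.2) show that $U_n$ is $\theta_n$-admissible. By interpolation and (4.1),
$$\|\Phi(U_n)\|_j\lesssim e_n^{0.99}\|\Phi(U_n)\|_{100j}^{0.01}\lesssim e_n^{0.99}\theta_n^j .$$
Hence (6.3) gives, for every $k$,
$$\|H_n\|_k\le C_k\,\theta_n^{C_0+17k/9}e_n^{0.99}. \tag{7.3}$$
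By (7.1), $\|H_n\|_{k_0}\le\theta_n^{-1}$ for small $\epsilon$.

The new error is $\Phi'(U_n)(1-\Pi_{\theta_{n+1}})H_n$ plus a quadratic remainder. We use (2.2), (4.1), (7.3) and $1.9-\frac{17}9=\frac1{90}$. For every $k\ge4$ we obtain
$$e_{n+1}\le C_k\big(\theta_n^{C_0+8-k/90}+\theta_n^{2C_0+16}e_n^{1.98}\big). \tag{7.4}$$
We fix one large $k$ and take $\epsilon$ small. Then (7.1) gives $e_{n+1}\le\theta_{n+1}^{-\mathsf a}$, which closes the induction. So $U_n$ converges in $\|\cdot\|_{k_0}$ to a zero $U$ of $\Phi$, with $\|U\|_{k_0}\lesssim\epsilon^3$.

**Step 2) Smoothness.** With $\epsilon$ now fixed, let $\mathsf a_*:=\liminf(-\log e_n/\log\theta_n)\ge\mathsf a$. If $\mathsf a_*$ were finite, (7.4) with large $k$ would give $1.9\,\mathsf a_*\ge1.98\,\mathsf a_*-2C_0-16$. This contradicts (7.1). Thus $e_n$ decays faster than every power of $\theta_n$, and (7.3) shows that $\sum\|H_n\|_k<\infty$ for all $k$. ∎

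**Proof of Theorem 1.1.** Let $U=(W,\mathfrak g)$ be given by Theorem 7.1. Set $\tilde g:=g_\varsigma+\chi_*\mathfrak g$ and $v:=v^\epsilon+W$. The equation $\Phi(U)=0$ is item 2. Items 1 and 3, and $\omega<\varepsilon_0$, follow for small $\epsilon$ from the choice of $\varsigma$, Lemma 3.3 and $\kappa>\frac12$. Finally, $|v(\tau,0)|^2=\rho_*+\epsilon c+O(\epsilon^2)$ in $C^1$ as a function of $c=\cos\tau$. This gives item 4. ∎

**Proof of Corollary 1.2.** The examples come from Lemma 3.1. The orbit of $u$ lies in the compact set $\{e^{i\alpha}v(\tau,\cdot):\alpha,\tau\in\mathbb T\}\subset H^1$.

Suppose that (1.2) holds. The free wave tends to zero in $L^2$ on balls of fixed radius, uniformly in their centres. Since $u$ is uniformly localized, each $x_j(t)$ stays bounded for large $t$, so $J\le1$. Since $u$ does not tend to zero locally, $J=1$.

We pass to the limit along subsequences of the times $\omega t\in2\pi\mathbb N$ and $\omega t\in\pi+2\pi\mathbb N$. We find that $|v(0,\cdot)|$ and $|v(\pi,\cdot)|$ are both translates of $|Q_1|$. Both have their centre of mass at the origin, so they coincide. This contradicts item 4. ∎
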